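\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\Path}{\mathcal{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\op}{\operatorname{op}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Hecke algebras and injectivity]
{Matrix units for Hecke algebras\\ and injectivity of group\\ von Neumann algebras in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which closed automorphism groups of locally finite trees have an injective group von Neumann algebra: they are the amenable groups and the groups which act $2$-transitively on the ends of their minimal subtree. More generally, suppose that a totally disconnected locally compact group acts properly on a geodesic space with two independent contracting elements. We prove that its von Neumann algebra is injective if and only if its full $C^*$-algebra is nuclear, and that this happens exactly when the group is, modulo a compact kernel, a boundary-$2$-transitive automorphism group of a tree. The proof splits Hecke operators into matrix units, and thereby turns injectivity into a bound on the number of double cosets.
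\end{abstract}

\maketitle

\section*{Introduction}

Let $L(G)$ be the von Neumann algebra generated by the regular representation of a locally compact group $G$. When $G$ is discrete, $L(G)$ is injective if and only if $G$ is amenable. But $L(G)$ is also injective whenever $G$ is connected \cite{Con} or of type~I, and it is an old problem to describe the groups for which $L(G)$ is injective or $C^*(G)$ is nuclear (see \cite{Pat}). The main difficulty lies with totally disconnected groups, and the basic test case is that of a closed non-amenable group $G$ of automorphisms acting minimally on a locally finite tree~$T$.

Houdayer and Raum took up this case in \cite{HR}. They proved that if $L(G)$ is injective, then $G$ is \emph{locally} $2$-transitive: the stabiliser of each vertex of degree at least three is $2$-transitive on its neighbours \cite[Theorem~C]{HR}. Caprace, Kalantar and Monod reached the much stronger conclusion that $G$ is $2$-transitive on the boundary $\partial T$, but under the stronger hypothesis that $G$ is of type~I \cite[Corollary~D]{CKM}. Their argument rests on Glimm's theorem, and does not apply to injective algebras. Houdayer and Morando have recently shown that boundary-$2$-transitive groups are of type~I \cite{HM}. So the type~I groups are now known, while the injectivity problem has remained open for the groups which are $2$-transitive locally but not on the boundary. In this paper we close this gap, and we solve the same problem for a much larger class of groups.

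Our approach is through the Hecke algebra $\He(G,K)$ of a compact open subgroup~$K$. If $K$ is normal, this is the group algebra of $G/K$, and there is a classical argument: injectivity provides a hypertrace, and the covariance of multiplication and translation operators shows that its restriction to $\ell^\infty(G/K)$ is an invariant mean. For general $K$ the Hecke algebra does not act on $\ell^\infty(G/K)$. However, an Huef, Kaliszewski and Raeburn \cite{aHKR} found a form of covariance which survives: cutting Hecke operators down by the minimal projections of $c_0(G/K)$ gives a system of matrix units. They used this to prove a Stone--von Neumann theorem for Hecke pairs. Our argument has a similar feature: we take Hecke operators apart into their matrix entries, and we reassemble the pieces in a way dictated by the geometry.

Section~\ref{sec-mu} carries this out for an arbitrary unimodular group. We first obtain a Kesten-type inequality (Proposition~\ref{kesten}), and deduce that when $L(G)$ is injective, any family of double cosets which satisfies a thin-triangles condition is small (Theorem~\ref{count}). In Section~\ref{sec-contr} we suppose that $G$ acts properly on a geodesic space with two independent contracting elements. This covers non-elementary actions on trees and hyperbolic spaces, and actions on CAT(0) spaces with rank-one isometries. We show that the resulting coincidences among double cosets force a Cartan decomposition $G=\bigcup_n Ca^nC$ with $C$ compact (Theorem~\ref{cartan}).

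Our main result (Theorem~\ref{main}) says that for these groups, injectivity of $L(G)$, nuclearity of $C_r^*(G)$ and nuclearity of $C^*(G)$ are equivalent, and hold exactly when $G$ acts properly, cocompactly and boundary-$2$-transitively on a tree. We do not assume that $G$ is unimodular or compactly generated, or that it has a lattice. Section~\ref{sec-trees} contains the solution of the problem for trees (Corollary~\ref{trees}), for all hyperbolic locally compact groups (Corollary~\ref{hyperbolic}), and for unimodular cocompact groups on products of trees (Corollary~\ref{products}).

Several ingredients have a history of their own. Lemma~\ref{haagerup} is an inequality of Haagerup type \cite{Haa}, and its proof adapts the centroid method for rapid decay \cite{CR,Sap}. Inequalities of this kind have been used to disprove injectivity by Nou for $q$-Gaussian algebras \cite{Nou} and by Caspers for right-angled Hecke algebras \cite{Cas}. The geometric alternative in Section~\ref{sec-contr} parallels one in the theory of quasimorphisms \cite{BF,CF,Ham}, and Lemma~\ref{pingpong} is a version of the extension lemma for contracting elements (see \cite{Yan}).

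\subsection*{Conventions}
All groups are locally compact and second countable, and all actions are continuous. Except in Corollary~\ref{hyperbolic}, $G$ has a compact open subgroup $K$. For a double coset $Z$ of $K$ we write $[Z]$ for its characteristic function and $\deg Z=|Z/K|$. The functions $[Z]$ form a basis of $\He(G,K)$. The \emph{position} of a pair $(x,y)=(gK,g'K)$ of cosets is the double coset $Kg^{-1}g'K$, and $f(x,y)$ denotes the value of $f\in\He(G,K)$ there. We put
\[
\|f\|_2^2=\sum_{y\in G/K}|f(K,y)|^2
\qquad\text{and}\qquad
(\rho(f)\xi)(x)=\sum_{y\in G/K}f(x,y)\xi(y)
\]
for $\xi\in\ell^2(G/K)$. We write $L(G,K)$ for the commutant of the quasi-regular representation of $G$ on $\ell^2(G/K)$. It is the von Neumann algebra generated by the range of $\rho$, and is isomorphic to a corner of $L(G)$. We denote by $M$ the multiplication representation of $\ell^\infty(G/K)$, and by $\epsilon_x$ the point mass at~$x$.

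An isometric action of $G$ on a metric space $X$ with base point $o$ is \emph{proper} if, with $|g|=d(o,go)$, each set $\{g\mid |g|\leq r\}$ is compact. We refer to \cite{BO} for the standard permanence properties of nuclearity and injectivity.

\section{Matrix units and injectivity}\label{sec-mu}

The pair $(M,\rho)$ is the basic example of a covariant pair in the sense of \cite{aHKR}. If $(x,y)$ has position $Z$, set $\upsilon_{x,y}=M(\epsilon_x)\rho([Z])M(\epsilon_y)$. What we need is that the $\upsilon_{x,y}$ are the standard matrix units on $\ell^2(G/K)$, and that each of them occurs in just one of the operators $\rho([Z])$:
\begin{equation}\label{cov}
M(\epsilon_x)\rho(f)M(\epsilon_y)=f(x,y)\,\upsilon_{x,y}
\quad\text{for $f\in\He(G,K)$.}
\end{equation}

When $G$ is unimodular we have $\deg Z=\deg Z^{-1}$ for all $Z$. Hence every $G$-invariant function $\phi\colon G/K\times G/K\to[0,\infty]$ satisfies the mass transport identity
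\begin{equation}\label{mtp}
\sum_{x\in G/K}\phi(x,m)=\sum_{y\in G/K}\phi(K,y)
\quad\text{for all $m\in G/K$.}
\end{equation}
Applying this to the squared moduli of matrix entries shows that the vector state $\tau$ defined by $\epsilon_K$ is a trace on $L(G,K)$. The elements $h_Z=(\deg Z)^{-1/2}[Z]$ are orthonormal for $\|\cdot\|_2$, and $\tau(\rho(h_Z)\rho(h_Z)^*)=1$.

\begin{prop}\label{kesten}
Suppose that $G$ is unimodular and $L(G,K)$ is injective. Then every non-empty finite set $F$ of double cosets satisfies
\[
|F|\leq \Bigl(\max_{Z\in F}\|\rho(h_Z)\|\Bigr)\Bigl\|\sum_{Z\in F}\rho(h_Z)\Bigr\|.
\]
\end{prop}

\begin{proof}
Write $A=L(G,K)$. Composing $\tau$ with a conditional expectation of $B(\ell^2(G/K))$ onto $A$ gives an $A$-central state which extends $\tau$. By the Connes--Kirchberg characterisation of such traces \cite[Theorem~6.2.7]{BO}, the functional $S\otimes T^{\op}\mapsto\tau(ST)$ extends to a state of $A\otimes_{\min}A^{\op}$. We represent $A^{\op}$ on $\ell^2(G/K)$ by transposing matrices. Since $\rho(h_Z)$ has real entries, it is the transpose of $\rho(h_Z)^*$, and therefore
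\[
|F|=\sum_{Z\in F}\tau\bigl(\rho(h_Z)\rho(h_Z)^*\bigr)\leq\|B\|,
\quad\text{where}\quad B=\sum_{Z\in F}\rho(h_Z)\otimes\rho(h_Z).
\]

Put $h=\sum_{Z\in F}h_Z$ and $c=\max_{Z\in F}\|\rho(h_Z)\|$. By \eqref{cov}, at most one summand of $B$ contributes to $(M(\epsilon_x)\otimes1)B(M(\epsilon_y)\otimes1)$, and this operator has norm at most $c\,h(x,y)$. For $\xi\in\ell^2(G/K)\otimes\ell^2(G/K)$, define $\tilde\xi(x)=\|(M(\epsilon_x)\otimes 1)\xi\|$, so that $\|\tilde\xi\|=\|\xi\|$. Then
\[
|(B\xi\mid\eta)|\leq c\sum_{x,y}h(x,y)\tilde\xi(y)\tilde\eta(x)
\leq c\,\|\rho(h)\|\,\|\xi\|\,\|\eta\|.
\]
Thus $\|B\|\leq c\|\rho(h)\|$.
\end{proof}

\begin{remark}
For normal $K$, the operators $\rho(h_Z)$ are the unitaries of the regular representation of $G/K$, and the inequality is Kesten's criterion for the amenability of $G/K$. In general $\|\rho(h_Z)\|$ can be much larger than $1$, and this is what leaves room for non-amenable groups such as $\mathrm{PGL}_2(\mathbb{Q}_p)$.
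\end{remark}

To use Proposition~\ref{kesten} we need upper bounds for the norms. We get them by sorting the matrix units $\upsilon_{x,y}$ into blocks. In a rooted tree, the block containing $\upsilon_{x,y}$ would be labelled by the centre of the tripod spanned by $x$, $y$ and the root.

\begin{defn}\label{centres}
Let $F$ be a finite set of double cosets, and let $\Omega_F$ be the set of pairs whose position belongs to $F$. We say that $F$ \emph{has centres of multiplicity $N$} if there are subsets $P(x)$ and $I(x,y)$ of $G/K$, defined for $x\in G/K$ and $(x,y)\in\Omega_F$ and each having at most $N$ elements, such that
\[
I(gx,gy)=gI(x,y)\quad\text{and}\quad P(x)\cap P(y)\cap I(x,y)\neq\emptyset
\]
for all $g\in G$ and $(x,y)\in\Omega_F$.
\end{defn}

No equivariance is asked of the sets $P(x)$.

\begin{lemma}\label{haagerup}
Suppose that $G$ is unimodular and $F$ has centres of multiplicity $N$. Then $\|\rho(f)\|\leq N^{3/2}\|f\|_2$ for every $f\in\He(G,K)$ supported on $F$.
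\end{lemma}

\begin{proof}
For each $(x,y)\in\Omega_F$, choose $m(x,y)\in P(x)\cap P(y)\cap I(x,y)$. For $m\in G/K$, let
\[
B_m=\sum_{m(x,y)=m}f(x,y)\,\upsilon_{x,y}
\qquad\text{and}\qquad
Q_m=\sum_{\{x\,\mid\, m\in P(x)\}}M(\epsilon_x).
\]
The function $\phi(x,m)=\sum_{\{y\,\mid\, m\in I(x,y)\}}|f(x,y)|^2$ is $G$-invariant. So by \eqref{mtp}, the square of the Hilbert--Schmidt norm of $B_m$ is at most
\[
\sum_x\phi(x,m)=\sum_{m'}\phi(K,m')
=\sum_{\{y\,\mid\,(K,y)\in\Omega_F\}}|f(K,y)|^2\,|I(K,y)|\leq N\|f\|_2^2.
\]
The projections $Q_m$ satisfy $B_m=Q_mB_mQ_m$ and $\sum_mQ_m\leq N$. For finitely supported $\xi$ and $\eta$, it follows from \eqref{cov} and the Cauchy--Schwarz inequality that
\begin{align*}
|(\rho(f)\xi\mid\eta)|
&=\Bigl|\sum_m(B_mQ_m\xi\mid Q_m\eta)\Bigr|\\
&\leq N^{1/2}\|f\|_2\sum_m\|Q_m\xi\|\,\|Q_m\eta\|
\leq N^{3/2}\|f\|_2\|\xi\|\,\|\eta\|.\qedhere
\end{align*}
\end{proof}

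\begin{thm}\label{count}
Suppose that $G$ is unimodular and $L(G,K)$ is injective. If a finite set $F$ of double cosets has centres of multiplicity $N$, then $|F|\leq N^6$.
\end{thm}

\begin{proof}
Lemma~\ref{haagerup} gives $\|\rho(h_Z)\|\leq N^{3/2}$ for $Z\in F$, and $\|\sum_{Z\in F}\rho(h_Z)\|\leq N^{3/2}|F|^{1/2}$. So $|F|\leq N^3|F|^{1/2}$ by Proposition~\ref{kesten}.
\end{proof}

\begin{remark}\label{open}
For general $G$, we shall apply the theorem to the kernel $G_0$ of the modular function. This is an open unimodular subgroup which contains $K$ and $[G,G]$. The space $\ell^2(G/K)$ is the direct sum of the translates of $\ell^2(G_0/K)$, so each operator in $L(G_0,K)$ extends to a block-diagonal operator in $L(G,K)$. Compression to $\ell^2(G_0/K)$ is a unital completely positive left inverse for this embedding. Hence $L(G_0,K)$ is injective whenever $L(G,K)$ is.
\end{remark}

\section{Groups with contracting elements}\label{sec-contr}

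In this section $G$ acts properly by isometries on a geodesic metric space $X$ with base point $o$. The space $X$ need not be locally compact, and the action need not be cocompact.

\begin{defn}\label{contracting}
An element $a\in G$ is \emph{contracting} if $n\mapsto a^no$ is a quasi-isometric embedding of $\Z$, and there exists $\kappa>0$ with the following property. Whenever $a^mo$ and $a^no$ are points of the orbit $\langle a\rangle o$ nearest to $p\in X$ and $q\in X$ respectively, and $n-m\geq\kappa$, every geodesic between $p$ and $q$ passes within $\kappa$ of $a^jo$ for all $m\leq j\leq n$.

Contracting elements $a_1$ and $a_2$ are \emph{independent} if, for each $r$, there are only finitely many pairs $(m,n)$ with $d(a_1^mo,a_2^no)\leq r$.
\end{defn}

\begin{example}\label{examples}
The property in Definition~\ref{contracting} is the standard constriction property of strongly contracting elements \cite[\S2]{ACT}. It holds for loxodromic isometries of hyperbolic spaces, and for rank-one isometries of proper CAT(0) spaces \cite[\S3 and Theorem~5.4]{BF}. In both cases, two such isometries are independent if their axes have no common endpoint at infinity.
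\end{example}

\begin{thm}\label{cartan}
Suppose that $G$ contains independent contracting elements $a_1$ and $a_2$, and that $L(G,K)$ is injective. Then $G$ is unimodular, and there is a compact subset $C$ of $G$ such that
\[
G=\bigcup_{n\geq0}Ca_1^nC.
\]
\end{thm}

The proof needs three lemmas, in which we assume only that $a_1$ and $a_2$ exist. We shall twice use the following consequence of the triangle inequality: if $p$ and $q$ lie within $r$ of one geodesic starting at $o$, then
\begin{equation}\label{radial}
d(p,q)\leq|d(o,p)-d(o,q)|+4r.
\end{equation}
We fix a constant $\kappa$ which works for both $a_i$. We let $t_i(p)$ be the least $n$ for which $a_i^no$ is a point of $\langle a_i\rangle o$ nearest to $p$. Then $t_i(o)=0$ and $t_i(a_ip)=t_i(p)+1$. Since $|a_i^{t_i(p)}|\leq 2d(o,p)$, the function $t_i$ is bounded on bounded sets.

\begin{lemma}\label{pingpong}
The group $G$ is not amenable, and there are subsets $A^-$, $A^+$ of $X$ and a constant $D\geq\operatorname{diam}Ko$ with the following properties.
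\begin{enumerate}
\item[(i)] The sets $A^-$, $A^+$ and $Ko$ are pairwise disjoint, and every geodesic between $A^-$ and $A^+$ passes within $D$ of $o$.
\item[(ii)] The semigroup $\Sigma=\{s\in G\mid s(X\setminus A^-)\subseteq A^+\}$ contains a positive power of $a_1$ and an element of $[G,G]$.
\item[(iii)] There is a finite set $\Phi\subseteq[G,G]$ such that $\Phi\Sigma\Phi$ contains every $g$ for which $|g|$ is large enough.
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that $\min(|t_1|,|t_2|)$ is bounded on $X$. If not, then for any $J\geq\kappa$ we can find $p$ such that $|t_1(p)|\geq J$, $|t_2(p)|\geq\kappa$ and $|a_2^{t_2(p)}|\geq J|a_1|$. A geodesic from $o$ to $p$ passes within $\kappa$ of $a_i^jo$ for all $j$ between $0$ and $t_i(p)$. For each $j$ between $0$ and $t_1(p)$ with $|j|\leq J$, there exists $l$ between $0$ and $t_2(p)$ such that $|a_1^j|$ and $|a_2^l|$ differ by at most $|a_2|$. Then $d(a_1^jo,a_2^lo)\leq|a_2|+4\kappa$ by \eqref{radial}. As $J$ is arbitrary, this contradicts independence.

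So we can choose an integer $R\geq\kappa$ such that $Ko$ and the four sets $U_i^\pm=\{p\mid \pm t_i(p)\geq R\}$ are pairwise disjoint. Then (i) holds with $A^\pm=U_1^\pm$ and $D=\max(\kappa,\operatorname{diam}Ko)$, and $\Sigma$ is a semigroup because $A^+\subseteq X\setminus A^-$.

Put $\alpha_i=a_i^{3R}$ and $W_i=\{p\mid t_i(p)\geq2R\}$. Then
\[
\alpha_i(X\setminus U_i^-)\subseteq W_i\subseteq U_i^+
\qquad\text{and}\qquad
\alpha_i^{-1}(X\setminus U_i^+)\subseteq U_i^-.
\]
Every non-trivial reduced word in $\alpha_1$ and $\alpha_2$ therefore moves $o$ into one of the sets $U_i^\pm$, and so lies outside $K$. Thus $G$ has a discrete free subgroup of rank two, and is not amenable. Moreover, a reduced word which begins with $\alpha_i$ and ends with $\alpha_1^{\pm1}$ maps $X\setminus A^\mp$ into $W_i$. So the elements
\[
v_1^+=\alpha_1\alpha_2\alpha_1^{-2}\alpha_2^{-1}\alpha_1,\quad
v_1^-=\alpha_1\alpha_2\alpha_1\alpha_2^{-1}\alpha_1^{-2},\quad
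v_2^\pm=\alpha_2\alpha_1^{\mp1}\alpha_2^{-1}\alpha_1^{\pm1}
\]
of $[G,G]$ satisfy $v_i^\pm(X\setminus A^\mp)\subseteq W_i$. In particular $\alpha_1$ and $v_1^+$ belong to $\Sigma$, which gives~(ii).

Every geodesic between $X\setminus U_i^+$ and $W_i$ passes within $\kappa$ of $a_i^Ro$, and hence within $E=\kappa+\max(|a_1^R|,|a_2^R|)$ of $o$. Suppose that $|g|>2E$, and choose $i$ and $j$ such that $go\notin U_i^+$ and $g^{-1}o\notin U_j^+$. A point $z\in W_i\cap gW_j$ would satisfy both
\[
d(go,z)\geq|g|+d(o,z)-2E
\qquad\text{and}\qquad
d(o,z)\geq|g|+d(go,z)-2E,
\]
which is impossible. So $gv_j^+(X\setminus A^-)$ is disjoint from $v_i^-(X\setminus A^+)$. This says that $(v_i^-)^{-1}gv_j^+\in\Sigma$, and (iii) follows.
\end{proof}

We keep $A^\pm$, $D$ and $\Sigma$ fixed for the rest of the section. Taking complements shows that each $s\in\Sigma$ also satisfies $s^{-1}(X\setminus A^+)\subseteq A^-$.

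\begin{lemma}\label{chain}
Let $s_1,\dots,s_n\in\Sigma$, and put $w_0=e$, $w_j=s_1\cdots s_j$ and $\sigma=\max_j|s_j|$. Let $p\in Ko$ and $q\in w_nKo$.
\begin{enumerate}
\item[(i)] Every geodesic from $p$ to $q$ passes within $D$ of each $w_jo$.
\item[(ii)] For each $z\in X$ there exists $l\in\{0,\dots,n\}$ such that every geodesic from $p$ to $z$, and every geodesic from $q$ to $z$, passes within $D+\sigma$ of $w_lo$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Ko$ misses $A^\pm$, we have $p\in w_jA^-$ for $j\geq1$ and $q\in w_jA^+$ for $j\leq n-1$. This gives (i) for $0<j<n$, and for $j=0$ and $j=n$ we can use the endpoints.

For (ii), let $l$ be the least index such that $z\notin w_lA^+$, or let $l=n$ if there is none. If $l\leq1$, then $p$ itself is within $D+\sigma$ of $w_lo$. If $l\geq2$, then $p\in w_{l-1}A^-$ and $z\in w_{l-1}A^+$, so geodesics from $p$ to $z$ pass within $D$ of $w_{l-1}o$. Similarly, if $l\geq n-1$, then $q$ is within $D+\sigma$ of $w_lo$. If $l\leq n-2$, then $z\notin w_lA^+$ implies $z\in w_{l+1}A^-$, while $q\in w_{l+1}A^+$. So geodesics from $q$ to $z$ pass within $D$ of $w_{l+1}o$.
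\end{proof}

The case $n=2$ of part (i) shows that lengths are almost additive on $\Sigma$:
\begin{equation}\label{additive}
|u|+|s|-2D\leq|us|\leq|u|+|s|
\quad\text{for $u,s\in\Sigma\cup\{e\}$.}
\end{equation}
In the next lemma, $G_0$ is the kernel of the modular function, as in Remark~\ref{open}.

\begin{lemma}\label{linear}
Let $S$ be a non-empty finite subset of $\Sigma\cap G_0$, and let $F_n$ be the set of double cosets which meet $S^n$. Then there is a constant $c$ such that, for the pair $(G_0,K)$ and every $n\geq1$, the set $F_n$ has centres of multiplicity $cn$.
\end{lemma}

\begin{proof}
Put $\sigma=\max_{s\in S}|s|$. For each $x=gK\in G_0/K$, choose a point $o_x\in gKo$ and a geodesic $\gamma_x$ from $o_x$ to $o$. If $o_{gK}$ and $o_{g'K}$ lie in one ball of radius $r$, then $|g^{-1}g'|\leq2r+2D$. So by properness, the number of cosets $m$ with $o_m$ in such a ball is bounded in terms of $r$ alone. Consequently there is a constant $\beta$ such that, for each geodesic of length $\ell$, at most $\beta(\ell+1)$ cosets $m$ have $o_m$ within $2D+\sigma$ of that geodesic.

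Define
\[
P(x)=\{m\mid d(o_m,o_x)\leq n\sigma+2D\text{ and }d(o_m,\gamma_x)\leq2D+\sigma\}.
\]
Only an initial segment of $\gamma_x$ of length at most $(n+1)\sigma+4D$ is relevant here, so $|P(x)|\leq\beta((n+1)\sigma+4D+1)$.

If the position of $(x,y)$ belongs to $F_n$, we can write $x=gK$ and $y=gs_1\cdots s_nK$ with $g\in G_0$ and $s_j\in S$. Let $I(x,y)$ consist of the cosets $gs_1\cdots s_jK$, for $0\leq j\leq n$, arising from all such expressions. This definition is equivariant. Fix one geodesic from $o_x$ to $o_y$; its length is at most $n\sigma+2D$. By Lemma~\ref{chain}(i), it passes within $2D$ of $o_m$ for every $m\in I(x,y)$. Hence $|I(x,y)|\leq\beta(n\sigma+2D+1)$.

Finally, take one such expression, and apply Lemma~\ref{chain}(ii) with $p=g^{-1}o_x$, $q=g^{-1}o_y$ and $z=g^{-1}o$. The coset $gs_1\cdots s_lK$ then belongs to $P(x)\cap P(y)\cap I(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cartan}]
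Let $a$ be any element of $\Sigma\cap G_0$; there is one by Lemma~\ref{pingpong}(ii). For $j\geq1$ we have $a^jo\in A^+$, so $a^j\notin K$. Thus the cosets $a^jK$ are distinct, and $|a^j|\to\infty$ by properness. In particular every coset of $G_0$ is unbounded, and so meets $\Sigma$ by Lemma~\ref{pingpong}(iii). We claim that
\begin{equation}\label{sigma-cartan}
\Sigma\subseteq\bigcup_{j\geq1}C_0a^jC_0,
\quad\text{where } C_0=\{g\in G\mid |g|\leq|a|+7D\}.
\end{equation}

Fix $s\in\Sigma$, and choose $s'\in\Sigma$ such that $ss'\in G_0$. Let $j\geq1$ be least such that $|a^j|\geq|s|$; then $|a^j|\leq|s|+|a|$. We apply Lemma~\ref{linear} to $S=\{a^j,ss'\}$. By Remark~\ref{open} and Theorem~\ref{count}, the $2^n$ formal words of length $n$ in the two letters $a^j$ and $ss'$ represent at most $(cn)^6$ double cosets. So for large $n$, two different words represent the same double coset. Looking at the first place where they differ, we obtain $u,v,v'\in\Sigma\cup\{e\}$ and $k,k'\in K$ such that
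\[
ua^jv=k\,uss'v'\,k'.
\]

Let $\gamma$ be a geodesic from $o$ to $ua^jvo$. By Lemma~\ref{chain}(i), it passes within $D$ of $uo$ and of $ua^jo$. The geodesic $k^{-1}\gamma$ runs from $Ko$ to $uss'v'Ko$, so the same lemma shows that $\gamma$ passes within $D$ of $kuo$ and of $kuso$. Left multiplication by $k$ changes lengths by at most $D$. Together with \eqref{additive}, this gives
\[
\bigl||u|-|ku|\bigr|\leq D
\qquad\text{and}\qquad
\bigl||ua^j|-|kus|\bigr|\leq|a|+3D.
\]
Now put $b=u^{-1}ku$. By \eqref{radial},
\[
|b|=d(uo,kuo)\leq5D
\qquad\text{and}\qquad
|a^{-j}bs|=d(ua^jo,kuso)\leq|a|+7D.
\]
Thus $s=b^{-1}a^j(a^{-j}bs)$ belongs to $C_0a^jC_0$, and \eqref{sigma-cartan} is proved. (The numbers $c$ and $n$ depend on $s$, but $C_0$ does not.)

By \eqref{sigma-cartan} and Lemma~\ref{pingpong}(iii), there is a compact set $C$ such that $G=\bigcup_{j\geq0}Ca^jC$. Since $a\in G_0$, the modular function is bounded, and hence trivial. So $G=G_0$, and we can repeat the argument with $a$ equal to the power of $a_1$ in Lemma~\ref{pingpong}(ii).
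\end{proof}

\section{The injectivity theorem}\label{sec-main}

Recall that a locally compact group is \emph{hyperbolic} if it has a compact generating set whose word metric is Gromov hyperbolic. We need two results about such groups. First, the stabiliser of each point of the boundary $\partial G$ is amenable (\cite[Theorem~6.8]{Ada}; see also \cite{CCMT}). The second is \cite[Theorem~D]{CCMT}: if a non-amenable hyperbolic group $G$ has a closed cocompact amenable subgroup, then it has a compact normal subgroup $W$ such that either $G/W$ is an almost connected simple Lie group of rank one, or $G/W$ acts properly and cocompactly on a locally finite tree with infinitely many ends, and $2$-transitively on those ends.

\begin{thm}\label{main}
Let $G$ be a locally compact group with a compact open subgroup $K$. Suppose that $G$ acts properly by isometries on a geodesic space $X$ and contains two independent contracting elements. Then the following are equivalent\textup:
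\begin{enumerate}
\item[(i)] $L(G,K)$ is injective.
\item[(ii)] $L(G)$ is injective.
\item[(iii)] $C_r^*(G)$ is nuclear.
\item[(iv)] $C^*(G)$ is nuclear.
\item[(v)] $G$ acts properly and cocompactly on a locally finite tree with infinitely many ends, and the action on the ends is $2$-transitive.
\end{enumerate}
When these conditions hold, $G$ is unimodular and compactly generated, and the orbit map $G\to X$ is a quasi-isometric embedding.
\end{thm}

To obtain nuclearity we again count double cosets. By a \emph{length} for $(G,K)$ we mean a symmetric subadditive function $\ell\colon G\to[0,\infty)$ which vanishes on $K$ and has compact sublevel sets. We write $N_\ell(n)$ for the number of double cosets on which $\ell\leq n$.

\begin{lemma}\label{nuclear}
If there is a length $\ell$ such that $N_\ell$ is bounded by a polynomial, then $C^*(G)$ is nuclear.
\end{lemma}

\begin{proof}
We use a theorem of Kirchberg and Vaillant \cite{KV}. It says that a unital $C^*$-algebra is nuclear if it has finite-dimensional self-adjoint subspaces $\C1=A_0\subseteq A_1\subseteq\cdots$, with dense union, such that $A_mA_n\subseteq A_{m+n}$ and $n^{-1}\log\dim A_n\to0$.

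Let $p$ be a finite sum of minimal central projections of $C^*(K)\subseteq C^*(G)$, so that $B=pC^*(K)$ is finite-dimensional. For $n\geq1$, let $A_n$ consist of the elements $pfp$ with $f\in C_c(G)$ supported where $\ell\leq n$. If $f$ is supported in $KgK$, then $pfp$ lies in the span of $B\delta_gB$. Thus $\dim A_n\leq(\dim B)^2N_\ell(n)$, and the theorem shows that $pC^*(G)p$ is nuclear. These corners form a directed family whose union is dense in $C^*(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The implications from (iv) to (iii), from (iii) to (ii) and from (ii) to (i) hold for all groups.

Suppose that (v) holds. After passing to an invariant subtree, we may assume that the tree is a union of lines, so that any two vertices lie on a line. Since $G$ fixes no point and no end, it contains a hyperbolic element $a$. By $2$-transitivity, every pair of vertices can be moved onto the axis of $a$, on which $\langle a\rangle$ has finitely many orbits of vertices. So $G$ has $O(n)$ orbits on pairs of vertices at distance at most $n$. Lemma~\ref{nuclear}, applied to the stabiliser of a vertex $v$ and the length $\ell(g)=d(v,gv)$, gives~(iv).

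Now suppose that (i) holds, and write $a=a_1$ and $t=t_1$. By Theorem~\ref{cartan}, $G$ is unimodular and $G=\bigcup_{n\geq0}Ca^nC$ for some compact set $C$, which we may take to be symmetric. Give $G$ the word metric for $C\cup\{a,a^{-1}\}$. An element $ca^nc'$ with $c,c'\in C$ has word length at most $n+2$, and $|ca^nc'|$ differs from $|a^n|$ by a bounded amount. Since $|a^n|$ grows linearly and the orbit map is Lipschitz, the orbit map is a quasi-isometric embedding.

We next show that $G$ is hyperbolic. For $g,g'\in G$, choose an expression $g^{-1}g'=ca^nc'$, and let $\Path(g,g')$ be the path $g,gc,gca,\dots,gca^n,g'$ in the Cayley graph. We claim that there exists $\delta$ such that, for all $z\in X$ and all choices of geodesics,
\begin{equation}\label{thin}
\text{$\Path(g,g')o$ lies within $\delta$ of $[go,z]\cup[z,g'o]$.}
\end{equation}
After translating by $(gc)^{-1}$, the endpoints become $p=c^{-1}o$ and $q=a^nc'o$. If $r$ bounds $|t|$ on $Co$, then $t(p)\leq r$ and $t(q)\geq n-r$. Suppose that $r+\kappa\leq j\leq n-r-\kappa$. By Definition~\ref{contracting}, $a^jo$ is within $\kappa$ of $[p,z]$ if $t(z)\geq j$, and within $\kappa$ of $[z,q]$ otherwise. The remaining points of the path are uniformly close to $p$ or $q$, and \eqref{thin} follows.

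Taking $z=g'o$ shows that $\Path(g,g')o$ is within $\delta$ of $[go,g'o]$. Since it joins the endpoints of this geodesic in steps of bounded size, the two are at uniformly bounded Hausdorff distance. It now follows from \eqref{thin} that $\Path(g,g')$ lies in a uniform neighbourhood of $\Path(g,g'')\cup\Path(g'',g')$ for every $g''\in G$. Also, $\Path(g,g')$ has bounded diameter when $g$ and $g'$ are equal or adjacent. A connected graph which has a family of paths with these two properties is hyperbolic \cite[Proposition~3.1]{Bow}.

So $G$ acts properly and cocompactly on a locally finite hyperbolic graph with vertex set $G/K$, and continuously on its compactification by $\partial G$. The sequence $a^nK$ converges to a point $\xi\in\partial G$. Every point of $\partial G$ is the limit of a sequence $c_ia^{n_i}c_i'K$ with $c_i,c_i'\in C$ and $n_i\to\infty$. Passing to a subsequence along which $c_i$ converges shows that the limit lies in $C\xi$. Hence $G=CG_\xi$, and the closed amenable subgroup $G_\xi$ is cocompact. Since $G$ is not amenable (Lemma~\ref{pingpong}), \cite[Theorem~D]{CCMT} applies. The Lie alternative is impossible because $G$ has a compact open subgroup, and we obtain~(v).
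\end{proof}

In the absence of contracting elements, Proposition~\ref{kesten} still gives a complete criterion whenever a Haagerup inequality is available. We say that $(G,K)$ has \emph{rapid decay} for a length $\ell$ if there is a polynomial $Q$ such that $\|\rho(f)\|\leq Q(n)\|f\|_2$ for all $f\in\He(G,K)$ supported where $\ell\leq n$.

\begin{cor}\label{rd}
Suppose that $G$ is unimodular and $(G,K)$ has rapid decay for $\ell$. Then conditions \textup{(i)--(iv)} of Theorem~\ref{main} are equivalent, and they hold if and only if $N_\ell$ is bounded by a polynomial.
\end{cor}

\begin{proof}
If (i) holds, then Proposition~\ref{kesten} gives $N_\ell(n)\leq Q(n)^2N_\ell(n)^{1/2}$, so $N_\ell(n)\leq Q(n)^4$. A polynomial bound implies (iv) by Lemma~\ref{nuclear}.
\end{proof}

\section{Applications to trees and hyperbolic groups}\label{sec-trees}

We now return to the problem in the introduction. Let $G$ be a closed group of automorphisms of a locally finite tree. If $G$ is amenable, then $L(G)$ is injective. If not, then $G$ stabilises no vertex, edge, end or pair of ends \cite{Neb}. It therefore contains two hyperbolic elements whose axes have no common end, and it has a unique minimal invariant subtree, on which it acts properly. So the following corollary covers all the remaining cases.

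\begin{cor}\label{trees}
Let $G$ be a non-amenable group acting properly and minimally on a locally finite tree $T$. Then the following are equivalent\textup:
\begin{enumerate}
\item[(i)] $L(G)$ is injective.
\item[(ii)] $C_r^*(G)$ is nuclear.
\item[(iii)] $C^*(G)$ is nuclear.
\item[(iv)] $G$ acts $2$-transitively on $\partial T$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem~\ref{main} applies with $X=T$, so (i)--(iii) are equivalent. If they hold, then the orbit map is a quasi-isometric embedding. An orbit is therefore coarsely dense in its convex hull, which is $T$ by minimality. So $\partial T$ is equivariantly homeomorphic to $\partial G$, and hence to the boundary of the tree in Theorem~\ref{main}(v). This gives (iv).

Conversely, suppose that (iv) holds. By minimality $T$ is a union of lines, and each line is a translate of the axis of one hyperbolic element. So the action is cocompact, and condition~(v) of Theorem~\ref{main} holds.
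\end{proof}

\begin{remark}
When the action is faithful, the theorem of Houdayer and Morando \cite{HM} says that (iv) implies that $G$ is of type~I. Thus a closed non-amenable subgroup of $\Aut(T)$ which acts minimally has an injective von Neumann algebra if and only if it is of type~I. This remark is the only place where we use \cite{HM}.
\end{remark}

\begin{cor}\label{hyperbolic}
Let $G$ be any hyperbolic locally compact group. Then $L(G)$ is injective if and only if $G$ has a closed cocompact amenable subgroup.
\end{cor}

\begin{proof}
Both conditions hold if $G$ is amenable, so suppose that it is not. Then $G$ contains two loxodromic elements with no common fixed point in $\partial G$, and it has a compact normal subgroup $W$ such that $G/W$ is either an almost connected simple Lie group of rank one or totally disconnected \cite[\S5]{CCMT}. In the first case $G$ is almost connected, so $L(G)$ is injective \cite{Con,Pat}, and the inverse image of a minimal parabolic subgroup is cocompact and amenable. In the second case $G$ has a compact open subgroup $K$, and Theorem~\ref{main} applies to its action on a locally finite hyperbolic graph with vertex set $G/K$. Its proof shows that injectivity gives a cocompact amenable subgroup. Conversely, such a subgroup gives condition~(v) by \cite[Theorem~D]{CCMT}.
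\end{proof}

\begin{example}
Suppose that a totally disconnected group $G$ acts properly and cocompactly on a proper CAT(0) space $X$, and contains two rank-one isometries whose axes have no common endpoint. By Theorem~\ref{main} and Example~\ref{examples}, if $L(G,K)$ is injective for even one compact open subgroup $K$, then $X$ is quasi-isometric to a tree.
\end{example}

A product of trees has no contracting elements, but we can treat it one factor at a time by passing to open subgroups.

\begin{cor}\label{products}
Let $T_1,\dots,T_r$ be locally finite trees whose vertices have degree at least three, and let $G$ be a closed unimodular subgroup of $\prod_i\Aut(T_i)$ which acts cocompactly on $\prod_iT_i$. Then $L(G)$ is injective if and only if $G$ contains a product $\prod_iH_i$, where each $H_i$ is a closed subgroup of $\Aut(T_i)$ acting $2$-transitively on $\partial T_i$. In that case $C^*(G)$ is nuclear.
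\end{cor}

\begin{proof}
We use two results of Burger and Mozes \cite[Lemma~3.1.1 and Proposition~3.1.2]{BM}. If a closed subgroup $H$ of $\Aut(T_i)$ is $2$-transitive on $\partial T_i$, then the stabiliser in $H$ of each vertex is transitive on the spheres about that vertex. Moreover, the intersection $H^{(\infty)}$ of the open finite-index subgroups of $H$ is again $2$-transitive on $\partial T_i$.

Suppose that $L(G)$ is injective. Fix $i$, choose a vertex $v_j\in T_j$ for each $j\neq i$, and let $U$ be the open subgroup of $G$ which fixes these vertices. Then $U$ is unimodular and acts properly and cocompactly on $T_i$, and $L(U)$ is injective because $U$ is open. Let $H$ be the image of $U$ in $\Aut(T_i)$. Since the kernel is compact, $H$ is unimodular and $L(H)$ is a direct summand of $L(U)$. A unimodular non-elementary hyperbolic group is not amenable \cite[Theorem~7.3]{CCMT}, and a cocompact action on a tree without leaves is minimal. So $H$ is $2$-transitive on $\partial T_i$ by Corollary~\ref{trees}. Put $H_i=H^{(\infty)}$.

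For each $n$, the subgroup of $U$ which fixes pointwise the $n$-balls about the $v_j$ is open and of finite index. Its image therefore contains $H_i$. Thus each $h\in H_i$ is the $i$th coordinate of a sequence in $G$ whose other coordinates converge to the identity. Since $G$ is closed, it contains $H_i$, and hence it contains $\prod_iH_i$.

Conversely, each $H_i$ has $O(n)$ orbits on pairs of vertices at distance at most $n$. So if $G$ contains $\prod_iH_i$, it has $O(n^r)$ orbits on such pairs in $\prod_iT_i$, and $C^*(G)$ is nuclear by Lemma~\ref{nuclear}.
\end{proof}

\end{document}
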